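\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\def\ZZ{\mathbb{Z}}
\def\RR{\mathbb{R}}
\def\P{{\bf P}}
\def\E{{\bf E}}
\def\MM{\mathcal{M}}
\def\la{\langle}
\def\ra{\rangle}
\def\lla{\langle\!\langle}
\def\rra{\rangle\!\rangle}
\def\pf{\noindent{\bf Proof.} }
\def\qed{{\hfill $\Box$\medskip}}

\begin{document}
\title{\bf The Phase Transition Is Continuous for the Long-Range Quantum Ising Model in a Random Transverse Field on $\ZZ^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the ground state of the ferromagnetic quantum Ising model on $\ZZ^d$ with power-law couplings and independent, identically distributed transverse fields. For every $d\ge1$, every summable power and every non-degenerate law of the fields, we prove that the spontaneous magnetization vanishes continuously at the critical point. When the critical coupling is positive, it vanishes at least as fast as a power. This disproves the prediction of Kov\'acs, Juh\'asz and Igl\'oi that the magnetization jumps.
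\end{abstract}
\noindent{\bf 2020 MR subject classification:} 82B44, 82B10, 60K35

\section{Introduction}

We determine the order of the ground-state phase transition of the long-range random transverse-field Ising model. Fix $d\ge1$ and $\alpha>d$. The environment consists of two independent families. The transverse fields $(h_x)_{x\in\ZZ^d}$ are i.i.d.\ with a law $\mu$ on $(0,\infty)$. The amplitudes $(b_{xy})$, indexed by unordered pairs of distinct sites, are i.i.d.\ with values in $(0,1]$, and satisfy $\E b_{xy}^{-s}<\infty$ for some $s>0$. Constant amplitudes and uniformly distributed amplitudes are both allowed. We write $\P$ for the law of the environment and $\E$ for its expectation.

Now fix the environment and a coupling constant $\lambda\ge0$, and put $K_{xy}=\lambda b_{xy}|x-y|^{-\alpha}$, where $|\cdot|$ is the Euclidean norm. For a finite set $S\subset\ZZ^d$ and $g\ge0$, consider the Hamiltonian
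\begin{equation}\label{e:H}
H_{S,g}=-\sum_{\{x,y\}\subset S}K_{xy}Z_xZ_y-\sum_{x\in S}h_xX_x-g\sum_{x\in S}Z_x
\end{equation}
on $(\mathbb C^2)^{\otimes S}$, where $X_x$ and $Z_x$ are the Pauli matrices at $x$. Let $\la\cdot\ra_{S,g}$ be the expectation in its ground state. The spontaneous magnetization and the critical coupling are defined by
$$
m_x(\lambda)=\lim_{g\downarrow0}\lim_{S\uparrow\ZZ^d}\la Z_x\ra_{S,g},\qquad m(\lambda)=\E m_0(\lambda),\qquad \lambda_c=\inf\{\lambda:m(\lambda)>0\}.
$$
By the Griffiths inequalities, the limits exist and $m$ is nondecreasing. If $\mu$ is bounded away from zero, comparison with a subcritical branching process gives $\lambda_c>0$.

Rigorous work on random transverse fields has concentrated on the existence of the two phases for nearest-neighbor couplings; see Campanino et al.\ \cite{CKP}, Aizenman et al.\ \cite{AKN} and Klein \cite{Klein}. Without disorder, Bj\"ornberg \cite{Bj} proved that the critical magnetization of the nearest-neighbor quantum model vanishes, following the classical result of Aizenman et al.\ \cite{ADS}. Both proofs use an infrared bound, which is not available in a random environment. The rounding theorem of Greenblatt et al.\ \cite{GAL} does apply to disordered quantum systems in low dimensions. It concerns the observable conjugate to the disorder, here $X_x$, and does not control $m$. Long-range couplings can also produce a jump of the magnetization, as in the classical $1/|x-y|^2$ chain \cite{ACCN}.

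The model (\ref{e:H}) was studied with the strong-disorder renormalization group by Juh\'asz et al.\ \cite{JKI} for $d=1$ and by Kov\'acs et al.\ \cite{KJI} for $d=3$. The latter authors argue that the magnetization has a positive limit as the critical point is approached from the ferromagnetic side, so that the transition is of mixed order. Our main result shows that this does not happen in any dimension.

\begin{thm}\label{t:main}
Suppose that $\mu$ is not a point mass. Then $\lambda_c<\infty$ and
$$m(\lambda_c)=\lim_{\lambda\downarrow\lambda_c}m(\lambda)=0.$$
Moreover, there is $\kappa=\kappa(d,\alpha,s)>0$ such that, if $\lambda_c>0$, then for some $C<\infty$,
$$m(\lambda)\le C(\lambda-\lambda_c)^{\kappa}\qquad\text{for all }\lambda\ge\lambda_c.$$
\end{thm}

The exponent $\kappa$ that we obtain is explicit but small, and we make no claim about the true rate.

Section 2 contains the notation, a positivity lemma for two copies of the system, and the graphical representation. In Section 3 we show that a sizable magnetization slightly above $\lambda$ forces a block condition at $\lambda$. In Section 4 we show by renormalization that the block condition implies long-range order. The two statements are combined in Section 5.

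The overall scheme, an open finite-volume condition which implies order, is that of Bezuidenhout and Grimmett \cite{BG}. Since the environment is constant in imaginary time, our blocks are independent only in space, and the condition asks for a rare block containing a very slow spin. To produce one, we lower the transverse field at a fraction $\varepsilon$ of the sites of a box of volume $V$. The probabilistic cost is $e^{-C\varepsilon^2V}$. If $m$ is not small, the lifetime of a spin then reaches roughly $e^{c\varepsilon V}$, which is far larger than the inverse of this cost. The quadratic cost is familiar from Chayes et al.\ \cite{CCFS}. The linear gain comes from imaginary-time versions of an inequality of Lebowitz \cite{Leb}, used as Lebowitz and Pfister \cite{LP} used it for the surface tension. The main difficulty is that $m$ is defined with a symmetry-breaking field, while the block must be slow in isolation. We remove the field for polynomially long times, lock nearby slow spins together, and amplify their lifetimes in two rounds.

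\section{Preliminaries}

Let $\Lambda_R=\{0,\dots,R-1\}^d$. A cube of side $R$ is a translate of $\Lambda_R$. Set
$$\beta=\alpha+\frac{2d+2}{s},\qquad \omega=\frac12\min\{1,\alpha-d\}.$$
Note that $\beta>d\ge1$. Call a cube of side $R$ \emph{regular} if $b_{xy}|x-y|^{-\alpha}\ge R^{-\beta}$ for all distinct $x,y$ in it. By Markov's inequality and a union bound, for large $R$,
\begin{equation}\label{e:reg}
\P(\Lambda_R\text{ is not regular})\le CR^{2d-s(\beta-\alpha)}\le 1/R.
\end{equation}
We also use the elementary bound
\begin{equation}\label{e:bdry}
\sum_{x\in\Lambda_L}\sum_{y\notin\Lambda_L}|x-y|^{-\alpha}\le CL^{d-\omega}.
\end{equation}

Consider a general Hamiltonian on a finite set $S$,
\begin{equation}\label{e:gen}
H=-\sum K_{xy}Z_xZ_y-\sum h_xX_x-\sum g_xZ_x,\qquad K_{xy}\ge0,\quad g_x\ge0,\quad h_x>0.
\end{equation}
All our matrices are real. By the Perron--Frobenius theorem in the $Z$-basis, the lowest eigenvalue $E$ is simple and has a positive unit eigenvector $\Omega$. Put $\hat H=H-E$. For $t_1\le\dots\le t_n$, write
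$$\la O_1(t_1)\cdots O_n(t_n)\ra=\big(\Omega,\,O_1e^{-(t_2-t_1)\hat H}O_2\cdots e^{-(t_n-t_{n-1})\hat H}O_n\Omega\big).$$
Factors inside a bracket are always understood to be arranged by increasing time. Brackets of products of the $Z_x(t)$ are the moments of a stationary Markov chain $\sigma(t)\in\{-1,1\}^S$, the ground-state process.

The autocorrelation $C_x(t)=\la Z_x(0)Z_x(t)\ra$ is the Laplace transform of a probability measure on $[0,\infty)$ with an atom of mass $\la Z_x\ra^2$ at zero. So it is nonincreasing, and $C_x(t)\ge\la Z_x\ra^2$. If $g\equiv0$, brackets containing an odd number of $Z$'s vanish by spin-flip symmetry. In that case $C_x$ decreases from $1$ to $0$, and
\begin{equation}\label{e:slope}
0<-t\dot C_x(t)\le1\qquad(t>0),
\end{equation}
where a dot denotes the time derivative.

The matrix $Y_x=X_xZ_x$ is antisymmetric, and $[H,Z_x]=-2h_xY_x$. Hence $\hat HZ_x\Omega=-2h_xY_x\Omega$. For $o,x\in S$ and $G(t)=\la Z_o(0)Z_x(t)\ra=\la Z_x(0)Z_o(t)\ra$, this gives
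\begin{equation}\label{e:Y}
\la Z_o(0)Y_x(t)\ra=\frac{\dot G(t)}{2h_x},\qquad \la Y_x(0)Z_o(t)\ra=-\frac{\dot G(t)}{2h_x}.
\end{equation}

Next, let $\tilde H$ be a second Hamiltonian of the form (\ref{e:gen}) on $S$, with
\begin{equation}\label{e:order}
K\ge\tilde K,\qquad g\ge\tilde g,\qquad h\le\tilde h.
\end{equation}
We work on the tensor product of the two spaces and mark the objects of the second copy with a tilde. Let $\lla\cdot\rra$ be the bracket of $H+\tilde H$, and put
$$D_x=\tilde X_x-X_x,\qquad W_x=D_xZ_x\tilde Z_x=Z_x\tilde Y_x-Y_x\tilde Z_x.$$
The following lemma is a form of the duplication method of Ginibre \cite{Gin} and Gallavotti \cite{Gal}.

\begin{lemma}\label{l:cone}
There is an orthonormal basis in which $-(H+\tilde H)$, $Z_x\pm\tilde Z_x$ and $D_x$ have nonnegative entries, each $Z_x\tilde Z_x$ is diagonal with entries $\pm1$, and all coordinates of $\Omega\otimes\tilde\Omega$ have the same sign.
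\end{lemma}
\pf At one site, let $|0\ra$ and $|1\ra=Z|0\ra$ be the eigenvectors of $X$ with eigenvalues $1$ and $-1$. Take
$$e_1=\tfrac{|00\ra+|11\ra}{\sqrt2},\quad e_2=\tfrac{|10\ra+|01\ra}{\sqrt2},\quad e_3=\tfrac{|00\ra-|11\ra}{\sqrt2},\quad e_4=\tfrac{|10\ra-|01\ra}{\sqrt2}.$$
The operators $\frac12(Z+\tilde Z)$, $\frac12(Z-\tilde Z)$, $\frac12(X+\tilde X)$ and $\frac12(\tilde X-X)$ exchange the pairs $(e_1,e_2)$, $(e_3,e_4)$, $(e_1,e_3)$ and $(e_2,e_4)$ respectively, and annihilate the other two vectors. Also $Z\tilde Z=\mathrm{diag}(1,1,-1,-1)$. We use the product basis. We have
\begin{equation}\label{e:split}
Z_xZ_y\pm\tilde Z_x\tilde Z_y=\tfrac12\big[(Z_x+\tilde Z_x)(Z_y\pm\tilde Z_y)+(Z_x-\tilde Z_x)(Z_y\mp\tilde Z_y)\big].
\end{equation}
By (\ref{e:order}), $-(H+\tilde H)$ is a nonnegative combination of these operators and of $Z_x\pm\tilde Z_x$, $X_x+\tilde X_x$ and $D_x$. Taking absolute values of coordinates therefore does not increase the energy. Since the ground state is unique, its coordinates have one sign.\qed

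The semigroup of $H+\tilde H$ also has nonnegative entries, so we obtain the following rule.
\begin{quote}
(P) A double bracket of factors $(Z_x\pm\tilde Z_x)(t)$ and $D_x(t)$ is nonnegative. Its absolute value does not increase if some $D_x$ is replaced by $W_x$, or if a factor $(Z_x\tilde Z_x)(t)$ is inserted.
\end{quote}
Iterating (\ref{e:split}), we recover the Griffiths inequalities. For products $F,F'$ of the $Z_x(t)$,
$$\la F\ra\ge\la F\ra^{\sim}\ge0,\qquad \la FF'\ra\ge\la F\ra\la F'\ra.$$
Sending the longitudinal field outside $S$ to infinity shows that, for $x\in S$,
\begin{equation}\label{e:plus}
m_x(\lambda)\le\la Z_x\ra\quad\text{for the Hamiltonian on $S$ with }g_y=\sum_{z\notin S}K_{yz}.
\end{equation}
Taking $S=\{x\}$ gives the first inequality below. The two-site system with $g=0$ has $\la Z_xZ_y\ra=K_{xy}/\sqrt{K_{xy}^2+(h_x+h_y)^2}$, which gives the second:
\begin{equation}\label{e:small}
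m_x(\lambda)\le\frac{C\lambda}{h_x},\qquad m_x(\lambda)\ge\frac{K_{xy}}{K_{xy}+h_x+h_y}\,m_y(\lambda).
\end{equation}

Finally, we recall the graphical representation; see \cite{AKN} and \cite[Chapter 9]{Gri}. Place cuts on each line $\{x\}\times\RR$, $x\in S$, at rate $h_x$, and bridges between the lines of $x$ and $y$ at rate $2K_{xy}$. Clusters are the connected components obtained by removing the cuts and adding the bridges. Weight the configurations on $S\times[-T,T]$ by $2^{\#\text{clusters}}$ and let $T\to\infty$. The limit $\phi_S$ is invariant under time shifts and has the following standard properties.
\begin{itemize}
\item[(G1)] For $H_{S,0}$, we have $C_x(t)=\phi_S((x,0)\leftrightarrow(x,t))$.
\item[(G2)] Let $S_1,\dots,S_n$ be disjoint subsets of $S$. Then $\phi_S$ stochastically dominates the configuration made of independent samples of the $\phi_{S_i}$ and independent Poisson bridges of rate $K_{xy}$ between sites $x,y$ in different sets $S_i$.
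\item[(G3)] $\la Z_x\ra_{S,g}\ge\phi_S[\tanh(g|\mathcal C_x|)]$, where $|\mathcal C_x|$ is the total length of the cluster of $(x,0)$.
\end{itemize}
Property (G2) is the usual comparison inequality, since adding a bridge multiplies the weight by at least $1/2$. Property (G3) follows from the FKG inequality, since the field tilts the measure by the increasing function $\prod_{\mathcal C}\cosh(g|\mathcal C|)$.

\section{Block conditions}

For positive integers $L\le R$, we say that the \emph{block condition} $\mathbf B(\lambda,L,R)$ holds if
$$\P\Big(\max_{x\in\Lambda_L}C_x(R^{6\beta})>1/R\Big)>1/R,$$
where $C_x$ is computed for $H_{\Lambda_L,0}$ at coupling $\lambda$. Set
$$\delta=\frac{\omega}{32\beta},\qquad\kappa=\frac{\delta}{1000\beta}.$$

\begin{prop}\label{p:block}
Suppose that $\mu$ is not a point mass, and let $\lambda>0$. For every sufficiently large integer $L$, if $m(\lambda+1/L)\ge L^{-\kappa}$, then $\mathbf B(\lambda,L,R)$ holds with $R=\lceil\exp(L^{d-3\delta/2})\rceil$.
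\end{prop}

The proof rests on three deterministic estimates, which we give in Sections 3.1--3.3. They hold for arbitrary Hamiltonians of the form (\ref{e:gen}).

\subsection{Removing the boundary field}

\begin{lemma}\label{l:free}
Let $H$ and $\tilde H$ satisfy (\ref{e:order}) with $h=\tilde h$, and put $\Delta_x=\la X_x\ra^{\sim}-\la X_x\ra$. Then $\Delta_x\ge0$. If $\la Z_x\ra\ge\rho>0$, then for all $T\ge0$,
$$\tilde C_x(T)\ge\rho^2\Big(1-\frac{2h_xT\Delta_x}{\rho^4}\Big).$$
\end{lemma}
\pf We have $\Delta_x=\lla D_x\rra\ge0$. Write $u=C_x$ and $v=\tilde C_x$. By (P) and (\ref{e:Y}),
$$\Delta_x\ge\big|\lla(Z_x\tilde Z_x)(0)\,W_x(t)\rra\big|=\frac{|u(t)\dot v(t)-\dot u(t)v(t)|}{2h_x}.$$
Since $u\ge\rho^2$, the derivative of $v/u$ is at least $-2h_x\Delta_x/\rho^4$. Now integrate from $0$, where $v/u=1$, and use $u(T)\ge\rho^2$ and $v(T)\ge0$.\qed

\subsection{Locking two slow spins}

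\begin{lemma}\label{l:lock}
If $g\equiv0$ and $K_{xy}>0$, then for all $T>0$,
$$\la Z_xZ_y\ra\ge C_x(T)C_y(T)-\frac1{K_{xy}T}.$$
\end{lemma}
\pf Let $H^-=H+2K_{xy}Z_xZ_y$, which reverses the sign of one coupling. In the $X$-basis, the off-diagonal entries of $H$ are nonpositive. The matrix $H^-$ has the same diagonal as $H$, and its off-diagonal entries have the same absolute values. So for a real unit vector $v$ we have $(v,H^-v)\ge(|v|,H|v|)\ge E$.

Let $U=T^{-1}\int_0^T\sigma_x(t)\sigma_y(t)\,dt$. By the Feynman--Kac formula,
$$\la e^{-2K_{xy}TU}\ra=\big(\Omega,e^{-T(H^--E)}\Omega\big)\le1.$$
Hence $U^-=\max\{-U,0\}$ has mean at most $1/(2K_{xy}T)$. Since $|U|\le1$, we have $U\ge U^2-2U^-$. Finally, $\la U\ra=\la Z_xZ_y\ra$, and the Griffiths inequalities give
$$\la U^2\ra\ge T^{-2}\int_0^T\!\!\int_0^TC_x(|t-t'|)\,C_y(|t-t'|)\,dt\,dt'\ge C_x(T)C_y(T).$$
The lemma follows.\qed

\subsection{Amplifying the lifetime}

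\begin{lemma}\label{l:der}
Suppose that $g\equiv0$. For all $o,x\in S$ and $T>0$ we have $\partial C_o(T)/\partial h_x\le0$. If $q=\la Z_oZ_x\ra>0$, then
$$-h_x\frac{\partial C_o(T)}{\partial h_x}\ge q^2\,C_o(T)^2\log\frac{q^2}{C_o(T)}.$$
\end{lemma}
\pf Take two identical copies and let $F=Z_o(0)Z_o(T)$. First-order perturbation theory expresses $\partial C_o(T)/\partial h_x$ as the integral over $t\in\RR$ of $\la FX_x(t)\ra-\la F\ra\la X_x\ra$. That is,
$$-\frac{\partial C_o(T)}{\partial h_x}=\frac12\int_\RR\lla(F-\tilde F)D_x(t)\rra\,dt.$$
As in (\ref{e:split}), $F-\tilde F=\frac12(F_++F_-)$, where $F_\pm=(Z_o\mp\tilde Z_o)(0)\,(Z_o\pm\tilde Z_o)(T)$. By (P), the integrand is nonnegative, which proves the first assertion.

Let $G(t)=\la Z_o(0)Z_x(t)\ra$. For $0<t<T$, put
$$w(t)=-\dot G(t)G(T-t)-G(t)\dot G(T-t).$$
In $\lla F_\pm W_x(t)\rra$, only the terms with one factor $Z_o$ in each copy survive the spin-flip symmetry. By (\ref{e:Y}),
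$$\lla Z_o(0)W_x(t)\tilde Z_o(T)\rra=\frac{w(t)}{2h_x},\qquad\lla\tilde Z_o(0)W_x(t)Z_o(T)\rra=-\frac{w(t)}{2h_x}.$$
So $\lla F_\pm W_x(t)\rra=\pm w(t)/h_x$. Applying (P) to $F_+$ and $F_-$ separately, we get
\begin{equation}\label{e:wr}
-h_x\frac{\partial C_o(T)}{\partial h_x}\ge\frac12\int_0^T|w(t)|\,dt.
\end{equation}

The Griffiths inequalities give $G(t)\ge qC_o(t)\ge qC_o(T)$ for $0\le t\le T$, and also $C_o(T)\ge qG(T)$. Furthermore,
$$w(t)=-G(t)G(T-t)\,\frac{d}{dt}\log\frac{G(t)}{G(T-t)}.$$
Therefore
$$\frac12\int_0^T|w(t)|\,dt\ge q^2C_o(T)^2\log\frac{G(0)}{G(T)}\ge q^2C_o(T)^2\log\frac{q^2}{C_o(T)}.$$
Together with (\ref{e:wr}), this proves the lemma.\qed

For the next lemma, fix $\MM\subset S$. Let $H_\theta$ be a Hamiltonian with $g\equiv0$ in which $h_x=\theta$ for all $x\in\MM$ and the other parameters do not depend on $\theta$. Let $C^\theta_x$ be its autocorrelation.

\begin{lemma}\label{l:amp}
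Let $A\subset\MM$, $0<\theta'<\theta$, $T>0$ and $0<p\le1$. Suppose that $C_x^\theta(T)\ge p$ for all $x\in A$, and that $K_{xy}T\ge2/p^2$ for all distinct $x,y\in A$. Then
$$C_o^{\theta'}(T')\ge p^4/12\quad\text{for all }o\in A,\qquad\text{where }T'=T\,(\theta/\theta')^{p^{12}|A|/500}.$$
\end{lemma}
\pf Put $q=p^2/2$ and fix $o\in A$. By Lemma \ref{l:lock} and monotonicity, $\la Z_oZ_x\ra\ge q$ for every $x\in A$ and every $H_\vartheta$ with $\vartheta\le\theta$. Define $\tau(\vartheta)$ by $C_o^\vartheta(\tau(\vartheta))=q^2/e$. By (\ref{e:slope}) and the implicit function theorem, $\tau$ is smooth. Since $q^2/e\le p$, we have $\tau(\theta)\ge T$.

Sum Lemma \ref{l:der} over $x\in\MM$, keeping only the terms with $x\in A$. At $t=\tau(\vartheta)$ this gives $-\vartheta\,\partial_\vartheta C_o^\vartheta(t)\ge|A|q^6/e^2$. Using (\ref{e:slope}) once more,
$$-\frac{d\log\tau}{d\log\vartheta}=\frac{-\vartheta\,\partial_\vartheta C_o^\vartheta(\tau)}{-\tau\,\dot C_o^\vartheta(\tau)}\ge\frac{|A|q^6}{e^2}\ge\frac{|A|p^{12}}{500}.$$
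Thus $\tau(\theta')\ge T'$. It remains to note that $q^2/e\ge p^4/12$.\qed

\subsection{Proof of Proposition \ref{p:block}}

Throughout the proof, $L$ is large, and the positive constants $c,C$ do not depend on $L$. Write $m_x=m_x(\lambda+1/L)$. Since $\mu$ is not a point mass, we can choose $0<a_3<a_2<a_1<a_0<a_*$ with $\mu((0,a_3])>0$ and $\mu([a_0,a_*])>0$. Call $x$ \emph{high} if $h_x\in[a_0,a_*]$. Set
$$\varepsilon=L^{-\delta},\qquad\rho=L^{-4\beta\kappa}=L^{-\delta/250},\qquad\ell=\lceil L^{4\delta}\rceil,\qquad n=\varepsilon\rho L^d.$$

\medskip\noindent\textbf{Step 1: magnetized high sites.} We first show that
\begin{equation}\label{e:high}
\P(0\text{ is high},\ m_0\ge\rho)\ge4\rho.
\end{equation}
Since $0\le m_0\le1$ and $\E m_0\ge L^{-\kappa}$, the event $\{m_0\ge L^{-\kappa}/2\}$ has probability at least $L^{-\kappa}/2$. Let $r=\lceil L^{2\kappa}\rceil$. Except with probability at most $L^{-\kappa}/4$, the cube $\Lambda_r$ is regular and contains a high site $x\ne0$. When both events occur, (\ref{e:small}) gives first $h_0\le CL^\kappa$ and then
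$$m_x\ge cr^{-\beta}L^{-2\kappa}\ge cL^{-(2\beta+2)\kappa}\ge\rho.$$
By translation invariance, the probability in (\ref{e:high}) is at least $L^{-\kappa}/(4r^d)\ge cL^{-(2d+1)\kappa}\ge4\rho$.

\medskip\noindent\textbf{Step 2: marking.} Mark each high site of $\Lambda_L$ independently with probability $\varepsilon$, and let $\MM$ be the set of marked sites. Partition $\ZZ^d$ into the cubes $\ell z+\Lambda_\ell$, $z\in\ZZ^d$, which we call cells. Let $A_0$ be the set of $x\in\MM$ such that $m_x\ge\rho$ and the cell of $x$ is regular. By (\ref{e:high}) and (\ref{e:reg}),
$$\E|A_0|\ge\varepsilon L^d(4\rho-1/\ell)\ge3n.$$
As $|A_0|\le L^d$, it follows that $\P(|A_0|\ge2n)\ge\varepsilon\rho$. So the event
$$\mathcal G=\{|A_0|\ge2n\}\cap\{\Lambda_L\text{ is regular}\}$$
has probability at least $\varepsilon\rho-1/L\ge1/L$.

In Steps 3--5 we work on $\mathcal G$. For $\theta\in[a_3,a_0]$, let $H_\theta$ be $H_{\Lambda_L,0}$ at coupling $\lambda$, with $h_x$ replaced by $\theta$ for $x\in\MM$.

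\medskip\noindent\textbf{Step 3: polynomial lifetimes.} Obtain $H_\theta^+$ from $H_\theta$ by raising the coupling to $\lambda+1/L$ and adding the boundary field of (\ref{e:plus}) for that coupling. By (\ref{e:plus}) and monotonicity, $\la Z_x\ra_\theta^+\ge m_x$. By (\ref{e:bdry}), $\|H^+_\theta-H_\theta\|\le CL^{d-\omega}$, so the ground-state energies satisfy $|E_\theta^+-E_\theta|\le CL^{d-\omega}$. Moreover,
$$\frac{d}{d\theta}(E_\theta^+-E_\theta)=\sum_{x\in\MM}\Delta_x(\theta),\qquad\Delta_x(\theta)=\la X_x\ra_\theta-\la X_x\ra_\theta^+\ge0.$$
Hence there is $\theta\in[a_1,a_0]$ with $\sum_{x\in\MM}\Delta_x(\theta)\le CL^{d-\omega}$.

Let $A_1$ be the set of $x\in A_0$ with $\Delta_x(\theta)\le L^{-\omega/2}$. Then
$$|A_0\setminus A_1|\le CL^{d-\omega/2}\le n/2.$$
Put $T_1=L^{\omega/4}$ and $p_1=\rho^2/2$. Since $L^{-\omega/4}\rho^{-4}\to0$, Lemma \ref{l:free} applied to $H_\theta^+$ and $H_\theta$, followed by monotonicity, gives
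$$C_x^{a_1}(T_1)\ge p_1\qquad(x\in A_1).$$

\medskip\noindent\textbf{Step 4: amplification within cells.} Let $A_2$ be the set of points of $A_1$ whose cell contains at least $\ell^{1/2}$ points of $A_1$. Then
$$|A_1\setminus A_2|\le(2L/\ell)^d\ell^{1/2}\le CL^{d-2\delta}\le n/2,$$
so $|A_2|\ge n$. Any cell that meets $A_2$ is regular. For distinct $x,y$ in such a cell,
$$K_{xy}T_1\ge\lambda\ell^{-\beta}T_1\ge cL^{\omega/8}\ge2/p_1^2.$$
Apply Lemma \ref{l:amp} to the points of $A_2$ in each cell, lowering $\theta$ from $a_1$ to $a_2$. Since $p_1^{12}\ell^{1/2}\ge c\rho^{24}L^{2\delta}$, we obtain
$$C_x^{a_2}(T_2)\ge p_2\qquad(x\in A_2),\qquad\text{where }T_2=\exp(L^\delta),\quad p_2=p_1^4/12.$$

\medskip\noindent\textbf{Step 5: amplification in the whole box.} Since $\Lambda_L$ is regular, all distinct $x,y\in A_2$ satisfy $K_{xy}T_2\ge\lambda L^{-\beta}T_2\ge2/p_2^2$. Apply Lemma \ref{l:amp} to $A_2$, lowering $\theta$ from $a_2$ to $a_3$. For $x\in A_2$ we get $C_x^{a_3}(T_3)\ge p_2^4/12$, where
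$$\log T_3\ge cp_2^{12}n\ge c\rho^{97}L^{d-\delta}\ge cL^{d-7\delta/5}.$$
For $R=\lceil\exp(L^{d-3\delta/2})\rceil$ we have $R\ge L$, $R^{6\beta}\le T_3$ and $1/R<p_2^4/12$. So on $\mathcal G$,
\begin{equation}\label{e:slow}
\max_{x\in\Lambda_L}C_x^{a_3}(R^{6\beta})>1/R.
\end{equation}

\medskip\noindent\textbf{Step 6: change of measure.} Replace the field at each marked site by an independent sample from $\mu$ conditioned on $(0,a_3]$, and leave the rest of the environment unchanged. Let $\P^\sharp$ be the law of the resulting environment in $\Lambda_L$. Let $\mathcal E$ be the event in the definition of $\mathbf B(\lambda,L,R)$. By (\ref{e:slow}) and monotonicity, $\P^\sharp(\mathcal E)\ge\P(\mathcal G)\ge1/L$.

Under $\P^\sharp$ the fields are i.i.d.\ and independent of the amplitudes. Their density $f$ with respect to $\mu$ satisfies $|f-1|\le C\varepsilon$, so $\int f^2d\mu\le1+C\varepsilon^2$. By the Cauchy--Schwarz inequality,
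$$L^{-2}\le\P^\sharp(\mathcal E)^2\le(1+C\varepsilon^2)^{L^d}\,\P(\mathcal E).$$
Therefore $\P(\mathcal E)\ge L^{-2}\exp(-CL^{d-2\delta})>1/R$, which is the block condition.\qed

\section{Renormalization}

We now connect the slow blocks to one another.

\begin{prop}\label{p:ren}
For every $\lambda_0>0$ there is $R_0$ such that, if $\lambda\ge\lambda_0$, $R\ge R_0$ and $\mathbf B(\lambda,L,R)$ holds for some $L\le R$, then $m(\lambda)>0$.
\end{prop}

Say that a cluster \emph{crosses} a time interval if it meets the time slices at both endpoints. It then has a point at every time in the interval. Let $\pi_S(T)$ be the $\phi_S$-probability that some cluster crosses $[0,T]$. By (G1), $\pi_S(T)\ge\max_{x\in S}C_x(T)$. The following lemma passes from one scale to the next.

\begin{lemma}\label{l:step}
Let $\lambda\ge\lambda_0$, and let $R$ be sufficiently large in terms of $\lambda_0$. If $L\le R$ and $\P(\pi_{\Lambda_L}(R^{6\beta})\ge1/R)\ge1/R$, then $R'=R^5$ satisfies
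\begin{equation}\label{e:step}
\P\big(\pi_{\Lambda_{R'}}(R'^{\,6\beta})\ge1-1/R'\big)\ge1-2/R'.
\end{equation}
\end{lemma}
\pf Put $T=R^{6\beta}/2$ and $N=\lfloor R^3/4\rfloor$. The cube $\Lambda_{R'}$ contains $R^4$ disjoint translates of $\Lambda_L$, and their environments are independent. By a Chernoff bound and (\ref{e:reg}), the following holds with probability at least $1-e^{-R^3/8}-1/R'\ge1-2/R'$. The cube $\Lambda_{R'}$ is regular, and it contains disjoint translates $S_1,\dots,S_{2N}$ of $\Lambda_L$ with $\pi_{S_i}(2T)\ge1/R$. Fix such an environment, and consider the dominated configuration in (G2).

Let $M=\lceil2R^{24\beta}\rceil$ and $I_k=[(k-1)T,(k+1)T]$ for $1\le k\le M$. We look for a cluster crossing $I_k$ in $S_1,\dots,S_N$ if $k$ is odd, and in $S_{N+1},\dots,S_{2N}$ if $k$ is even. Since the $N$ samples are independent, the search fails for a given $k$ with probability at most $e^{-N/R}$.

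If all searches succeed, choose such clusters $\mathcal C_1,\dots,\mathcal C_M$. The clusters $\mathcal C_k$ and $\mathcal C_{k+1}$ lie in different sets $S_i$, and both are present throughout $[kT,(k+1)T]$. The additional bridges between them therefore have total intensity at least $\lambda R^{-5\beta}T=\lambda R^\beta/2$. If every consecutive pair is joined, some cluster crosses $[0,MT]$, and $MT\ge R'^{\,6\beta}$. A union bound gives
$$1-\pi_{\Lambda_{R'}}(R'^{\,6\beta})\le M\big(e^{-N/R}+e^{-\lambda_0R^\beta/2}\big)\le1/R'.$$
This proves (\ref{e:step}).\qed

\noindent\textbf{Proof of Proposition \ref{p:ren}.} Let $R_k=R^{5^k}$ and $T_k=R_k^{6\beta}$. The block condition implies the hypothesis of Lemma \ref{l:step}, and the conclusion of that lemma implies its hypothesis at the next scale. So (\ref{e:step}) holds with $R'=R_k$ for every $k\ge1$.

The cubes $B_k=(R_k,0,\dots,0)+\Lambda_{R_k}$, $k\ge1$, are disjoint, and $B_k\cup B_{k+1}\subset\Lambda_{2R_{k+1}}$. If $R_0$ is large, then with $\P$-probability at least $1/2$, for every $k\ge1$ we have $\pi_{B_k}(T_k)\ge1-1/R_k$ and the cube $\Lambda_{2R_{k+1}}$ is regular. Fix such an environment.

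Apply (G2) to $S=B_1\cup\dots\cup B_j$. Suppose that $B_k$ and $B_{k+1}$ contain clusters crossing $[0,T_k]$ and $[0,T_{k+1}]$ respectively. The additional bridges between these clusters have intensity at least
$$\lambda(2R_k^5)^{-\beta}T_k=\lambda2^{-\beta}R_k^\beta.$$
So, with $\phi_S$-probability at least
$$1-\sum_{k\ge1}\big(R_k^{-1}+\exp(-\lambda_02^{-\beta}R_k^\beta)\big)\ge\frac12,$$
some point of $B_1\times\{0\}$ belongs to a cluster of length at least $T_j$. By (G3),
$$\sum_{x\in B_1}\la Z_x\ra_{S,g}\ge\frac12\tanh(gT_j).$$
Use monotonicity in the volume, let $j\to\infty$, and then let $g\downarrow0$. This gives $\sum_{x\in B_1}m_x(\lambda)\ge1/2$. Averaging over the environment, we conclude that $|B_1|\,m(\lambda)\ge1/4$.\qed

\section{The continuity theorem}

We can now prove Theorem \ref{t:main}.

First we check that $\lambda_c<\infty$. In a system of two sites $x,y$ with $g=0$, we have $\la X_x\ra=(h_x+h_y)/\sqrt{K_{xy}^2+(h_x+h_y)^2}$. Jensen's inequality gives
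$$C_x(t)\ge\exp\big(-t\,(Z_x\Omega,\hat HZ_x\Omega)\big)=\exp(-2th_x\la X_x\ra),$$
which tends to $1$ as $\lambda\to\infty$. By monotonicity in the volume, for any fixed $R\ge2$ the condition $\mathbf B(\lambda,2,R)$ holds for all large $\lambda$. Proposition \ref{p:ren} then gives $m(\lambda)>0$.

If $\lambda_c=0$, then $m(\lambda)\le\E\min\{1,C\lambda/h_0\}$ by (\ref{e:small}). The right side vanishes at $\lambda=0$ and tends to $0$ as $\lambda\downarrow0$, as required.

Suppose now that $\lambda_c>0$. Let $R_0$ be given by Proposition \ref{p:ren} with $\lambda_0=\lambda_c/2$. We claim that $\mathbf B(\lambda_c,L,R)$ fails whenever $R\ge R_0$ and $L\le R$. Indeed, for each environment the finite-volume quantity $\max_xC_x(R^{6\beta})$ is continuous in $\lambda$, and both inequalities in the block condition are strict. If the condition held at $\lambda_c$, then by Fatou's lemma it would hold at some $\lambda\in(\lambda_c/2,\lambda_c)$. Proposition \ref{p:ren} would give $m(\lambda)>0$, contrary to the definition of $\lambda_c$.

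By the claim and Proposition \ref{p:block}, there is an integer $L_0$ such that
$$m(\lambda_c+1/L)<L^{-\kappa}\qquad\text{for all integers }L\ge L_0.$$
For $0<t\le1/L_0$, take $L=\lfloor1/t\rfloor$. Since $m$ is nondecreasing,
$$m(\lambda_c)\le m(\lambda_c+t)\le(2t)^\kappa.$$
Letting $t\downarrow0$ gives $m(\lambda_c)=\lim_{\lambda\downarrow\lambda_c}m(\lambda)=0$. Since $m\le1$, the power bound extends to all $\lambda\ge\lambda_c$ after increasing the constant. This completes the proof of Theorem \ref{t:main}.\qed

\end{document}
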